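\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\ho}{\left(\frac{d}{dt} -\Delta \right)}
\newcommand{\on}{\overline\nabla}
\newcommand{\ov}{\overline}
\newcommand{\e}{\epsilon}
\newcommand{\II}{{I\!I}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Example}[theorem]{Example}
\newtheorem{defses}[theorem]{Definition}
\theoremstyle{remark}
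\newtheorem{remark}[theorem]{Remark}
\begin{document}

\title[Entire spacelike MCF]{Classification of entire spacelike mean curvature flows in any codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the entire solutions to spacelike mean curvature flow in $\R^{n,m}$, together with their locally uniform limits, for all $n$ and $m$, assuming only that no time slice contains a null line. A flow is determined by its initial data and by the null half-spaces which contain it at each time. We characterise the families of half-spaces which occur, and find the sharp modulus of continuity in time which forces smoothness. As applications, we show that every $1$-Lipschitz map is the initial value of uncountably many smooth spacelike flows which exist for all time, and we classify the self-expanders coming out of a cone without null lines.
\end{abstract}
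\maketitle
\tableofcontents

\section{Introduction}\label{s:intro}

Mean curvature flow (MCF) of spacelike $n$-dimensional submanifolds of the pseudo-Euclidean space $\R^{n,m}$ has an unusually good existence theory. Lambert and Lotay \cite[Theorem 1.3]{LL}, motivated in part by the $\mathrm{G}_2$-Laplacian flow, proved that every smooth entire spacelike graph is the initial value of a flow which exists for all time, whatever the codimension $m$. They also pointed out that this flow need not be the only one. It is therefore natural to ask for a description of \emph{all} solutions of the Cauchy problem.

In this article we show that the missing data are the null half-spaces which contain the flow at each time. These act as a moving boundary condition at infinity: they determine the flow, and they may be prescribed subject to conditions which involve only convex geometry. We assume nothing about curvature or completeness. When $m\geq2$ graphs are not ordered, so the usual comparison principle is unavailable, and there is new behaviour: for instance, the asymptotic cone of a smooth flow can rotate along an arbitrary Lipschitz path (Example \ref{ex:rotate}).

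\subsection{Main results}
We write points of $\R^{n,m}$ as $X=(x,y)\in\R^n\times\R^m$ and set $Q(X)=\ip XX=|x|^2-|y|^2$. In contrast to \cite{LL}, $|\cdot|$ always denotes the Euclidean norm. A \emph{Lipschitz graph} is the graph of a $1$-Lipschitz map $\R^n\to\R^m$. The graphs $M_t$ of $u(\cdot,t)$ move by spacelike MCF if
\begin{equation}\label{eq:MCF}
\frac{\partial u}{\partial t}=g^{ij}D^2_{ij}u,\qquad g_{ij}=\delta_{ij}-D_iu\cdot D_ju>0 .
\end{equation}

\begin{defses}
An \emph{entire flow} on $[0,T)$ is a continuous map $u:\R^n\times[0,T)\to\R^m$ which is a smooth spacelike solution of \eqref{eq:MCF} for $t>0$. A \emph{weak flow} on $[0,T)$ is a locally uniform limit of entire flows, defined on intervals $[0,T_j)$ with $\liminf T_j\geq T$, such that no slice $M_t$ of the limit contains a complete null line.
\end{defses}

\noindent In particular, every entire flow whose initial graph is spacelike, or merely contains no null line, is a weak flow.

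Entire flows in codimension 1 were studied by Ecker \cite{EckerEntire,EckerNull}, and compact flows in higher codimension by Li and Salavessa \cite{LiSalavessa}. For $n=m=1$, examples of non-uniqueness were found by Halldorsson \cite{Halldorsson}. In that case the slope in null coordinates solves the logarithmic diffusion equation, for which Rodr\'iguez and V\'azquez \cite{RV} constructed solutions with prescribed flux at infinity. The closest elliptic result is the classification of entire constant mean curvature hypersurfaces in $\R^{n,1}$ by their domains of dependence, due to Bonsante, Seppi and Smillie \cite{BSS}. Recently, Herv\'as \cite{Hervas} has developed spacelike Brakke flows with boundary under local uniform spacelikeness assumptions, and Vogiatzi and Zhou \cite{VZ} have treated uniformly spacelike entire curves with normal bundle of mixed signature.

\subsubsection*{Uniqueness}
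Let $\cN$ be the set of nonzero null vectors, and for $A\subset\R^{n,m}$ let $\sigma_A(\xi)=\sup_{X\in A}\ip X\xi$. The \emph{domain} of a Lipschitz graph $M$ is
\[D(M):=\{q\in\R^{n,m}\,|\,\ip q\xi<\sigma_M(\xi)\text{ for all }\xi\in\cN\}.\]
For a spacelike hypersurface this is the domain of dependence.

\begin{Example}
A uniformly spacelike graph has $D(M)=\R^{n,m}$. The Grim Reaper $u=\log\cosh x+t$ has $D(M_t)=\{y>|x|+t-\log2\}$.
\end{Example}

\begin{theorem}\label{thm:unique}
Two weak flows on $[0,T)$ which have the same initial data, and the same domain at each time, are equal.
\end{theorem}

\noindent See Proposition \ref{prop:unique} for the proof.

\subsubsection*{Classification}
We now describe the families of domains which occur. The first notion below adapts the regular domains of Bonsante \cite{Bonsante}.

\begin{defses}\label{def:family}
A \emph{regular domain} is a nonempty set which is the interior of an intersection of half-spaces $\{\ip q{\xi_i}\leq c_i\}$, where $\xi_i\in\cN$ and $\ip{\xi_i}{\xi_k}\leq0$ for all $i,k$. We allow the empty intersection $\R^{n,m}$. A \emph{family} on $[0,T)$ is a relatively open set $\cD\subset\R^{n,m}\times[0,T)$ whose slices $D_t$ are regular domains. We write $D_{[s,t]}=\bigcap_{s\leq\tau\leq t}D_\tau$.
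\begin{enumerate}[(a)]
\item $\cD$ is \emph{left-continuous} if, for each $t\in(0,T)$, any open set which lies in $D_s$ for all $s<t$ sufficiently close to $t$ also lies in $D_t$.
\item If $\cD'$ is a family on $[0,T')$, $T'\leq T$, we write $\cD'\preceq\cD$ if
\[D'_s\cap D_{[s,t]}\subset D'_t\subset D_t\qquad\text{for all }0\leq s\leq t<T'.\]
\item $\cD$ is \emph{minimal} if $\cD'\preceq\cD$ and $D_0'=D_0$ imply $D'_t=D_t$ for all $t<T'$.
\end{enumerate}
\end{defses}

\noindent Thus $\cD'\preceq\cD$ means that $\cD'$ lies in $\cD$ and loses points only when $\cD$ forces it to. Every non-increasing family is minimal, see Lemma \ref{lem:monotone}.

\begin{theorem}\label{thm:main}
Let $n,m\geq1$, let $0<T\leq\infty$ and let $M_0$ be a Lipschitz graph containing no null line. The map $(M_t)\mapsto(D(M_t))$ is a bijection from the weak flows on $[0,T)$ starting at $M_0$ onto the left-continuous minimal families on $[0,T)$ with $D_0=D(M_0)$.
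\end{theorem}

\noindent See Theorem \ref{thm:exist} for an existence statement which does not assume minimality.

\subsubsection*{Regularity}
A \emph{modulus} is a continuous, concave, strictly increasing function $\omega$ on $[0,\infty)$ with $\omega(0)=0$. We say that $\cD$ \emph{has modulus} $\omega$ if for all $t\in(0,T)$ and $R>0$
\[\sup\{\dist(q,D_t)\,|\,q\in D_s,\ |q|\leq R\}=O(\omega(t-s))\qquad\text{as }s\uparrow t,\]
and that $\cD$ is \emph{Lipschitz} if this holds with $\omega(s)=s$. Such families are left-continuous.

\begin{theorem}\label{thm:regularity}
Let $M_t$ be a weak flow and let $\omega$ be a modulus.
\begin{enumerate}[(a)]
\item For $t>0$, the flow is a smooth spacelike solution of \eqref{eq:MCF} near every point of $M_t\cap D(M_t)$. Every other point of $M_t$ is the initial point of a null ray in $M_t$.
\item If the family $D(M_t)$ has modulus $\omega$ and
\begin{equation}\label{eq:Osgood}
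\int_0^1\frac{ds}{\omega(s)}=\infty,
\end{equation}
then $M_t$ is an entire flow.
\item If \eqref{eq:Osgood} fails then, for all $n$ and $m$, there is a weak flow with a non-increasing family of modulus $\omega$ which contains a null ray at some positive time.
\end{enumerate}
\end{theorem}

\noindent Part (a) may be compared with the description of light rays in weak solutions of the prescribed mean curvature equation by Bartnik and Simon \cite{BartnikSimon}.

\subsection{Applications}
The theorems above give a well-posed Cauchy problem for smooth flows.

\begin{cor}\label{cor:cauchy}
Let $M_0$ be a Lipschitz graph containing no null line, and let $\cD$ be a minimal (for example, non-increasing) family with $D_0=D(M_0)$ which has a modulus satisfying \eqref{eq:Osgood}. Exactly one entire flow starts at $M_0$ and has $D(M_t)=D_t$ for all $t$.
\end{cor}

\noindent For the constant family, \eqref{eq:vertical} and Lemma \ref{lem:barrier} give $|u(x,t)-u(x,0)|\leq\sqrt{2nt}$, and we recover the existence statement of \cite[Theorem 1.3]{LL}. By letting the domains move we obtain the optimal class of initial data, null lines included.

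\begin{theorem}\label{thm:all}
A map $u_0:\R^n\to\R^m$ is the initial value of an entire flow if and only if it is $1$-Lipschitz. In that case it is the initial value of uncountably many entire flows on $[0,\infty)$.
\end{theorem}

A \emph{self-expander coming out of} a cone $L$ is a graph $M$ such that $\sqrt t\,M$ is an entire flow starting at $L$.

\begin{theorem}\label{thm:expanders}
Let $L$ be a Lipschitz graph which is a cone with vertex $0$ and contains no null line. The map $M\mapsto D(M)$ is a bijection from the self-expanders coming out of $L$ onto the regular domains $D$ such that $rD\subset D$ for all $r\geq1$ and $\bigcup_{r>0}rD=D(L)$.
\end{theorem}

\begin{remark}
When $M_0$ contains a null line we prove existence and non-uniqueness, but we do not classify the flows. Condition \eqref{eq:Osgood} is sharp among conditions on the modulus; we do not claim that every entire flow satisfies it.
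\end{remark}

\subsection{Summary}
The article is organised as follows.

\smallskip
\noindent Sections \ref{s:prelim}--\ref{s:local} set up the tools.
\begin{itemize}
\item Section \ref{s:prelim} contains the convex geometry. We use the Fitzpatrick function from the theory of monotone operators \cite{Fitzpatrick}; see \cite{KS} for its pseudo-Euclidean form.
\item Section \ref{s:evol} gives maximum principles for a penalised flow. The use of quasi-spheres as barriers comes from \cite{EckerEntire,LL}.
\item In Section \ref{s:local} we prove a local gradient estimate which needs no bound on the mean curvature, by doubling variables in the manner of \cite{IshiiLions,AndrewsClutterbuck}. We then show that \eqref{eq:Osgood} excludes null rays.
\end{itemize}
\noindent Sections \ref{s:entire}--\ref{s:applications} prove the remaining results.
\begin{itemize}
\item In Section \ref{s:entire} we construct flows by pushing them into one half-space at a time. The picture is that of Moreau's sweeping process \cite{Moreau}.
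\item In Section \ref{s:global} we prove uniqueness and complete the classification. Two-point maximum principles for the scalar product have been used for maximal submanifolds of pseudo-hyperbolic space \cite{LTW,SST}. Our main observation is that $Q(X-Y)$ still obeys a maximum principle after division by a product of positive solutions of the heat equation.
\item Section \ref{s:applications} contains the applications and examples.
\end{itemize}
\noindent Appendix \ref{app:penalised} gives long-time existence for the penalised flow.

\section{Preliminaries}\label{s:prelim}

In this section we collect the facts about domains and Lipschitz graphs which do not involve the flow.

\subsection{Basic notation}
We write $B_r(p)$ for the closed Euclidean ball in $\R^{n,m}$, and $B_r=B_r(0)$. The gradient $\on$ and the projections $\top$, $\perp$ are taken with respect to $\ip\cdot\cdot$. Convergence of graphs means locally uniform convergence of the graph functions. We set $E(A)=\{\xi\in\cN\,|\,\sigma_A(\xi)<\infty\}$.

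\subsection{Regular domains}

\begin{lemma}\label{lem:regular}
A regular domain satisfies $D=\{q\,|\,\ip q\xi<\sigma_D(\xi)\text{ for all }\xi\in\cN\}$. If $\xi,\eta\in E(D)$ then $D+\xi\subset D$ and $\ip\xi\eta\leq0$.
\end{lemma}
\begin{proof}
Take the $\xi_i$ in Definition \ref{def:family} to have Euclidean length $1$. A point $q\notin D$ is a limit of points each violating one of the defining inequalities, and a subsequential limit $\xi$ of the corresponding $\xi_i$ has $\sigma_D(\xi)\leq\ip q\xi$. As $D$ is open, the first claim follows. Since $D+[0,\infty)\xi_i\subset D$, any $\xi\in E(D)$ has $\ip{\xi_i}\xi\leq0$ for all $i$. Hence $D+[0,\infty)\xi\subset D$, which in turn gives $\ip\xi\eta\leq0$.
\end{proof}

Let $\cD$ be a family. Because $\cD$ is open, $D_{[s,t]}$ is open and $\sigma_{D_t}(\xi)$ is lower semicontinuous in $(\xi,t)$. Moreover, for $t_1>0$ each point of $D_{t_1}$ lies in $D_{[s,t_1]}$ for some $s<t_1$. So if $\cD'\preceq\cD$ and $0<t_1<T'$, then
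\begin{equation}\label{eq:closed}
D'_t=D_t\text{ for all }t<t_1\quad\Longrightarrow\quad D'_{t_1}=D_{t_1}.
\end{equation}

\begin{lemma}\label{lem:monotone}
A non-increasing family is minimal. Conversely, a minimal family such that $\ip\xi\eta\leq0$ for all $\xi,\eta\in\bigcup_tE(D_t)$ is non-increasing.
\end{lemma}
\begin{proof}
If $\cD$ is non-increasing, $\cD'\preceq\cD$ and $D'_0=D_0$, then $D_t=D_0'\cap D_{[0,t]}\subset D'_t$. For the converse fix $s$, and let $D'_t=D_t$ for $t\leq s$ and $D'_t=D_t\cap D_s$ for $s<t<T'$. If $T'$ is close to $s$ this is a family with $\cD'\preceq\cD$. Hence $D_t\subset D_s$ for all $t$ slightly larger than $s$. Since each point of $D_t$ also lies in the slices at slightly earlier times, the claim follows by continuous induction.
\end{proof}

\subsection{Lipschitz graphs}
Let $M$ be the graph of a $1$-Lipschitz map $u$, so that $Q(X-Y)\geq0$ for $X,Y\in M$. We define
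\[\delta_M(q):=\sup_{X\in M}-Q(X-q),\qquad F_M(q):=\delta_M(q)+Q(q)=\sup_{X\in M}\big(2\ip Xq-Q(X)\big).\]
Then $\delta_M=0$ on $M$ and
\begin{equation}\label{eq:vertical}
\delta_M(x,y)\geq|y-u(x)|^2,
\end{equation}
so $M=\{\delta_M=0\}$. The Fitzpatrick function $F_M$ is convex. Both functions are lower semicontinuous jointly in $(M,q)$, as is $\sigma_M(\xi)$ in $(M,\xi)$.

\begin{lemma}\label{lem:ends}
Let $M$ be a Lipschitz graph.
\begin{enumerate}[(a)]
\item If $\xi\in\cN$ and $\sigma_M(\xi)\leq c$, there are points $X_r\in M$, $r>0$, with $Q(X_r)\leq2rc$ and $X_r/r\to\xi$ as $r\to\infty$.
\item Let $M_k\to M$ be Lipschitz graphs, and let $X_k\in M_k$ be such that $|X_k|\to\infty$ and $Q(X_k)/|X_k|$ is bounded above. Along a subsequence,
\[\frac{X_k}{|X_k|}\to\xi\in\cN,\qquad\frac{Q(X_k)}{2|X_k|}\to c\in\R,\qquad\text{where }\sigma_M(\xi)\leq c.\]
\end{enumerate}
\end{lemma}
\begin{proof}
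(a) Let $X_r$ be the point of $M$ with the same $x$-coordinate as $r\xi$. Then
\[|X_r-r\xi|^2=-Q(X_r-r\xi)\leq2rc-Q(X_r),\]
and the Lipschitz condition gives $Q(X_r)\geq-C(1+r)$. Both claims follow.

(b) Pass to a subsequence for which both limits exist, with $c\in[-\infty,\infty)$. For $Y\in M$ take $Y_k\in M_k$ converging to $Y$. Dividing $Q(X_k-Y_k)\geq0$ by $2|X_k|$ gives $\ip Y\xi\leq c$. In particular $c$ is finite, and so $Q(\xi)=0$.
\end{proof}

The next lemma is a uniform version of the properness result of Cheng and Yau \cite{ChengYau}; compare \cite[Lemma 5.1]{LL}. It applies to single graphs by regarding them as constant in time.

\begin{lemma}\label{lem:proper}
Let $M_t$, $t\in[0,T)$, be Lipschitz graphs depending continuously on $t$, and let $M^j_t$ be Lipschitz graphs converging to $M_t$ locally uniformly in space and time. Then $\cD=\{(q,t)\,|\,q\in D(M_t)\}$ is open. For each compact $\cC\subset\cD$ there are $c,C>0$ such that, for all large $j$,
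\[Q(X-q)\geq c|X|-C\qquad\text{whenever }(q,t)\in\cC\text{ and }X\in M_t\cup M^j_t.\]
\end{lemma}
\begin{proof}
Openness follows from lower semicontinuity of $\sigma_{M_t}(\xi)$ and compactness of $\cN\cap\{|\xi|=1\}$. If the estimate fails, there are $(q_k,t_k)\to(q,t)\in\cC$ and points $X_k$, on graphs converging to $M_t$, with $|X_k|\to\infty$ and $\limsup Q(X_k-q_k)/|X_k|\leq0$. Lemma \ref{lem:ends}(b) gives $\xi\in\cN$ with $\sigma_{M_t}(\xi)\leq\ip q\xi$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:domain}
For a Lipschitz graph $M$, the domain $D(M)$ is the interior of $\{\delta_M<\infty\}$.
\begin{enumerate}[(a)]
\item Each point of $M\setminus D(M)$ is the initial point of a null ray in $M$.
\item If $M$ contains a null line with direction $\xi$, then $\ip\cdot\xi$ is constant on $M$, $M+\R\xi=M$ and $D(M)=\emptyset$.
\item Otherwise $D(M)$ is a regular domain, $M\subset\{\delta_M<\infty\}\subset\ov{D(M)}$, and $\sigma_{D(M)}=\sigma_M$ on $\cN$.
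\end{enumerate}
\end{lemma}
\begin{proof}
Let $P=\{q\,|\,\ip q\xi\leq\sigma_M(\xi)\text{ for all }\xi\in\cN\}$. Since $D(M)$ is open, it is the interior of $P$. Lemma \ref{lem:proper} gives $D(M)\subset\{\delta_M<\infty\}$. The points of Lemma \ref{lem:ends}(a) satisfy $-Q(X_r-q)\geq2r(\ip q\xi-c+o(1))$, so $\{\delta_M<\infty\}\subset P$. The same points show that $\ip\xi\eta\leq0$ for $\xi,\eta\in E(M)$.

If $X\in M$, $\xi\in\cN$ and $\ip X\xi=\sigma_M(\xi)$, then for all $Y\in M$ and $a\geq0$
\[Q(Y-X-a\xi)=Q(Y-X)-2a\ip{Y-X}\xi\geq0,\]
so $X+a\xi\in M$. This proves (a). If $X+\R\xi\subset M$, the displayed inequality holds for all $a\in\R$, so $\ip\cdot\xi$ is constant on $M$, and (b) follows.

Finally let $q$ be in the relative interior of the convex hull of $M$. If $q\notin D(M)$ then $\ip\cdot\xi$ is constant on $M$ for some $\xi\in\cN$, and $M$ contains a null line. So in case (c) we have $D(M)\neq\emptyset$ and $P=\ov{D(M)}$, which gives the remaining claims.
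\end{proof}

\section{Evolution inequalities}\label{s:evol}

Our existence proof passes through flows with a forcing term, so in this section we derive the maximum principles in a class which includes these.

\subsection{Penalised flows}

\begin{defses}
A \emph{potential} is a smooth function $\Phi(X,t)\geq0$ which is convex in $X\in\R^{n,m}$. A \emph{penalised flow} is a continuous family of Lipschitz graphs which for $t>0$ is smooth and spacelike, with normal velocity $H+(\on\Phi)^\perp$.

A \emph{limit flow} is a family $M_t$, $t\in[0,T)$, of Lipschitz graphs without null lines which is a locally uniform limit of penalised flows $M^j_t$, whose potentials $\Phi_j$ vanish, for large $j$, on each compact subset of $\cD=\{(q,t)\,|\,q\in D(M_t)\}$.
\end{defses}

Weak flows are limit flows with $\Phi_j=0$. By Lemmas \ref{lem:proper} and \ref{lem:domain}, $\cD$ is a family, which we call the family of the flow. We write $\delta(q,t)$ and $\delta^j(q,t)$ for $\delta_{M_t}(q)$ and $\delta_{M^j_t}(q)$. Convexity gives
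\begin{equation}\label{eq:sign}
\begin{gathered}
\ip{X-q}{\on\Phi(X,t)}\geq0\quad\text{if }\Phi(q,t)=0,\\
\ip{X-Y}{\on\Phi(X,t)-\on\Phi(Y,t)}\geq0 .
\end{gathered}
\end{equation}
If $0\in D_{[t_1,t_2]}$ then, by Lemma \ref{lem:proper}, we may choose $C_0$ and $c>0$ so that
\begin{equation}\label{eq:h}
h(X,t):=Q(X)+2nt+C_0\geq1+c|X|
\end{equation}
on $M_t$ and $M_t^j$, for $t\in[t_1,t_2]$ and large $j$.

\subsection{Maximum principles}
A \emph{local minimum} at a time $t>0$ will mean a minimum among nearby points at times not exceeding $t$.

\begin{lemma}\label{lem:MP}
Let $M_t$ and $\widetilde M_t$ be penalised flows with potentials $\Phi$ and $\widetilde\Phi$.
\begin{enumerate}[(a)]
\item At a local minimum of a smooth function $\psi(X,t)$ over $X\in M_t$, the vector $\on\psi$ is normal and
\[\partial_t\psi-\tr_{TM_t}\on^2\psi+\ip{\on\psi}{\on\Phi}\leq0 .\]
\item At a local minimum of a smooth function $\Psi(X,Y,t)$ over $M_t\times\widetilde M_t$, the vectors $\on_X\Psi$ and $\on_Y\Psi$ are normal, and for all orthonormal bases $e_i$ of $T_XM_t$ and $\tilde e_i$ of $T_Y\widetilde M_t$
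\[\partial_t\Psi+\ip{\on_X\Psi}{\on\Phi}+\ip{\on_Y\Psi}{\on\widetilde\Phi}\leq\sum_i\on^2\Psi\big((e_i,\tilde e_i),(e_i,\tilde e_i)\big).\]
\end{enumerate}
\end{lemma}
\begin{proof}
In (b), the derivative of $\Psi$ in time along the normal motion is nonpositive. Its second derivative along the pair of geodesics with velocities $(e_i,\tilde e_i)$ is nonnegative. Sum over $i$ and subtract; the terms containing the mean curvature vectors cancel. Part (a) is the case where $\Psi$ does not depend on $Y$.
\end{proof}

The bases will be chosen as follows. For $Q(Z)\neq0$ let $S_Ze=e-2\ip eZZ/Q(Z)$ be the reflection in $Z^\perp$.

\begin{lemma}\label{lem:frames}
Any two spacelike $n$-planes $\Pi$, $\widetilde\Pi$ have orthonormal bases $e_i$, $\tilde e_i$ with $\ip{S_Ze_i}{\tilde e_i}\geq1$ for all $i$.
\end{lemma}
\begin{proof}
As $\widetilde\Pi^\perp$ is negative definite, the orthogonal projection from the spacelike plane $S_Z\Pi$ to $\widetilde\Pi$ does not decrease $Q$. Take its singular value decomposition.
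\end{proof}

\begin{remark}\label{rem:transfer}
We apply Lemma \ref{lem:MP} to limit flows in the following way. Consider the part of a limit flow over $\{|x|\leq R\}\times[t_1,t_2]$. Let $\psi$ be defined near this set, lower semicontinuous, and Lipschitz in $X$ uniformly in $t$. Suppose that on this part of the flow $\psi$ is somewhere negative, but nonnegative where $|x|=R$ or $t=t_1$. The minima of $\psi$ over the corresponding parts of $M^j_t$ converge to its minimum over the limit, and the minimisers $(X_j,t_j)$ subconverge to a minimiser. For large $j$ they are therefore local minima. We call them \emph{approximate minimisers}. The same applies to functions of two points.
\end{remark}

\subsection{$C^0$ quantities}
We now show that quasi-spheres centred in $\cD$ are barriers.

\begin{lemma}\label{lem:barrier}
For a limit flow, and any $s<t$ and $q$ in the closure of $D_{[s,t]}$,
\begin{equation}\label{eq:barrier}
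\delta(q,t)\leq\delta(q,s)+2n(t-s).
\end{equation}
If $\cC\subset\cD$ is compact and $j$ is large, then $\delta^j$ satisfies \eqref{eq:barrier} whenever $\{q\}\times[s,t]\subset\cC$.
\end{lemma}
\begin{proof}
We start with the second claim. For $\eta>0$, Lemma \ref{lem:proper} shows that $Q(X-q)+(2n+\eta)\tau$ attains its minimum over $X\in M^j_\tau$, $\tau\in[s,t]$. By Lemma \ref{lem:MP}(a) and \eqref{eq:sign} it does so at $\tau=s$. Now let $\eta\to0$.

Lemma \ref{lem:proper} also gives $\delta^j\to\delta$ on $\cD$, so \eqref{eq:barrier} holds on $D_{[s,t]}$. A point of the closure is approached along a segment in $D_{[s,t]}$, and we pass to the limit using convexity of $F_{M_s}$ and lower semicontinuity of $F_{M_t}$.
\end{proof}

\subsection{Gradient and curvature quantities}
Let $v^2=m+\sum_{A=1}^mQ(\nabla y^A)$ be the gradient function of \cite{LL}. A bound on $v$ is equivalent to uniform spacelikeness, and so to uniform parabolicity of \eqref{eq:MCF}. Write $\|\II\|$ for the positive norm of the second fundamental form. We use the following pointwise inequalities, which hold along any spacelike MCF \cite[Corollaries 3.5 and 3.10]{LL}:
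\begin{equation}\label{eq:LL}
\ho v^2\leq0,\qquad\ho\|\II\|^2\leq-\frac2m\|\II\|^4 .
\end{equation}

\section{Local estimates}\label{s:local}

In this section we show that a limit flow is smooth inside $\cD$, and that it cannot touch $\partial\cD$ if \eqref{eq:Osgood} holds.

\subsection{Interior regularity}

\begin{proposition}\label{prop:interior}
A limit flow is a smooth spacelike solution of \eqref{eq:MCF} near every $(X_*,t_*)$ with $t_*>0$ and $X_*\in M_{t_*}\cap D_{t_*}$.
\end{proposition}
\begin{proof}
Choose $r,\tau>0$ so that $I=[t_*-2\tau,t_*+2\tau]\subset(0,T)$ and $B_{2r}(X_*)\times I\subset\cD$. Let $c,C$ be the constants of Lemma \ref{lem:proper} for this set. Throughout, $j$ is large and $P\in M^j_{t_0}\cap B_r(X_*)$, where $|t_0-t_*|\leq\tau$.

\medskip
\noindent\textbf{Step 1:} \emph{After decreasing $\tau$, we have $\delta^j(P,s)\leq4n(t_0-s)$ for $s\in[t_0-\tau,t_0]$.}
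Since $M_{t_*}\subset\ov{D_{t_*}}$, the set
\[A=\tfrac14B_{2r}(X_*)+\tfrac34\big(M_{t_*}\cap B_{C/c+r}\big)\]
is a compact subset of $D_{t_*}$. Decrease $\tau$ so that $A\times I\subset\cD$ and so that, for large $j$ and $s\in I$, each point of $M^j_s\cap B_{C/c}$ is within $r/3$ of $M_{t_*}$.

The supremum $d=\delta^j(P,s)$ is attained at some $X\in M^j_s\cap B_{C/c}$, and then $q=\frac14P+\frac34X\in A$. Convexity of the Fitzpatrick function gives
\[\delta^j(q,s)\leq\tfrac14d+\tfrac3{16}Q(X-P)=\tfrac1{16}d .\]
By Lemma \ref{lem:barrier},
\[\tfrac9{16}d=-Q(P-q)\leq\delta^j(q,t_0)\leq\tfrac1{16}d+2n(t_0-s),\]
which is the claim.

\medskip
\noindent\textbf{Step 2:} \emph{The gradient estimate.}
Let $|w|\leq r$. For $X,Y\in M^j_t$ and $t\in[t_0-\tau,t_0]$ put $\ell=\sqrt{Q(X-Y)}$, $\varphi(\ell)=L(1-e^{-\ell})$ and
\[\Psi=\varphi(\ell)+Q(X-P-w)+Q(Y-P+w)-2Q(w)+K(t_0-t).\]
With $C_1=2C+2r^2$ we have $\Psi\geq c(|X|+|Y|)-C_1+K(t_0-t)$. Take $K=\max\{8n,C_1/\tau\}$. Then $\Psi\geq0$ at $t=t_0-\tau$, and $\Psi(X,X,t)=2Q(X-P)+K(t_0-t)\geq0$ by Step 1. So if $\Psi$ is somewhere negative, it has a local minimum at which $0<\ell\leq\ell_0:=C_1/c$.

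At this point let $Z=(X-Y)/\ell$, take the bases of Lemma \ref{lem:frames}, and put $\alpha_i=\ip{e_i}Z$, $\beta_i=\ip{\tilde e_i}Z$. As $Q(Z)=1$, both $\sum\alpha_i^2$ and $\sum\beta_i^2$ are at least $1$. The Hessian of $\varphi(\ell)$ in the direction $(e_i,\tilde e_i)$ is
\begin{multline*}
\varphi''(\alpha_i-\beta_i)^2+\frac{\varphi'}\ell\big(Q(e_i-\tilde e_i)-(\alpha_i-\beta_i)^2\big)\\
=\varphi''(\alpha_i-\beta_i)^2+\frac{\varphi'}\ell\big(2-2\ip{S_Ze_i}{\tilde e_i}-(\alpha_i+\beta_i)^2\big)
\leq-\frac{2Le^{-\ell_0}}{1+\ell_0}(\alpha_i^2+\beta_i^2).
\end{multline*}
Since $\Phi_j$ vanishes at $P\pm w$, the two inequalities in \eqref{eq:sign} show that the forcing terms in Lemma \ref{lem:MP}(b) have nonnegative sum. Hence $-K\leq4n-4Le^{-\ell_0}/(1+\ell_0)$, which is false for large $L$, independent of $j$, $P$, $t_0$ and $w$.

For such $L$ we have $\Psi\geq0$. Taking $Y=P$ and $t=t_0$ gives $2\ip{X-P}w\leq L\ell+\ell^2$ for all $|w|\leq r$. Letting $X\to P$, we obtain $2r|e|\leq L\sqrt{Q(e)}$ for all $e\in T_PM^j_{t_0}$. So $v$ is bounded near $(X_*,t_*)$, uniformly in $j$.

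\medskip
\noindent\textbf{Step 3:} \emph{Higher derivatives.}
Near $(X_*,t_*)$ the $M^j_t$ solve \eqref{eq:MCF}. Let $\eta(x,t)$ be a cutoff function supported there. By Step 2, $\nabla\eta$ and $(\frac d{dt}-\Delta)\eta$ are bounded. So \eqref{eq:LL} gives $\frac2m\eta^2\|\II\|^4\leq C'\|\II\|^2$ at a maximum of $\eta^2\|\II\|^2$. This bounds $D^2u^j$ and $\partial_tu^j$ locally, and so $Du^j$ is uniformly H\"older continuous in space and time. Interior Schauder estimates now bound all derivatives, and we pass to the limit.
\end{proof}

Together with Lemma \ref{lem:domain}(a), this proves Theorem \ref{thm:regularity}(a).

\subsection{Excluding null rays}
We shall need the following condition on the potentials, which is trivially satisfied by weak flows.
\begin{itemize}
\item[(R)] For all $t_*\in(0,T)$, $p\in D_{t_*}$ and $\xi\in E(D_{t_*})$ there is $t_0<t_*$ such that $\Phi_j$ vanishes, for large $j$, on each compact subset of $(p+[0,\infty)\xi)\times[t_0,t_*]$.
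\end{itemize}

\begin{proposition}\label{prop:Osgood}
Suppose that a limit flow satisfies \emph{(R)} and that its family has a modulus $\omega$ satisfying \eqref{eq:Osgood}. Then it is an entire flow.
\end{proposition}
\begin{proof}
By Proposition \ref{prop:interior} it suffices to rule out a point $X_*\in M_{t_*}\setminus D_{t_*}$ with $t_*>0$. Translate so that $0\in D_{t_*}$, and choose $\xi\in\cN$ with $\ip{X_*}\xi=\sigma_{D_{t_*}}(\xi)=1$. Take $t_0>t_*-1$ as in (R), with $p=0\in D_{[t_0,t_*]}$. Let $h$ be as in \eqref{eq:h} and put
\[f=1-\ip X\xi,\qquad h_*=h(X_*,t_*).\]
Fix $R$ so that $X_*$ lies over $\{|x|<R\}$ and $h\geq h_*+4$ on the flow where $|x|=R$. We only consider the part of the flow over $\{|x|\leq R\}\times[t_0,t_*]$. On it we have $Q>-L_*$ for some $L_*\geq1$. Since $M_t\subset\ov{D_t}$, there is $\lambda>0$ with $f\geq-\lambda\omega(t_*-t)$ for $t$ close to $t_*$.

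For $k\geq k_0$, where $k_0$ is large, define $t_k$, $\e_k$ and $\gamma_k$ by
\[\lambda\omega(t_*-t_k)=\e_k=4^{-k},\qquad\gamma_k=\frac1{10}\min\Big\{\frac{t_{k+1}-t_k}{\e_k},1\Big\}.\]
By \eqref{eq:Osgood}, $\sum\gamma_k=\infty$. We may assume $L_*\e_{k_0}\leq1$. Set $L_{k_0}=L_*$, $b_{k_0}=0$ and
\[L_{k+1}=2L_k+\frac{\gamma_k}{4\e_k},\qquad b_{k+1}=b_k+\frac{\gamma_k}2-2L_k\e_k .\]
Then $L_k\e_k\leq1$ for all $k$, and $b_k-4L_k\e_k$ increases by $\gamma_k/4$ at each step. Hence $b_k\to\infty$. We obtain a contradiction by proving inductively that
\begin{equation}\label{eq:induction}
h+L_kf\geq b_k\ \text{ on }M_{t_k}\qquad\text{and}\qquad b_k\leq h_*+1 .
\end{equation}
This is clear for $k=k_0$. Assume it for $k$, and drop the index from $L_k$, $b_k$, $\e_k$, $\gamma_k$. Write $s=t-t_k$. Each test function below has gradient $2X-\mu\xi$ with $\mu$ positive and bounded, so the forcing term in Lemma \ref{lem:MP}(a) is nonnegative by (R) and \eqref{eq:sign}.

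\medskip
\noindent\textbf{Step 1:} \emph{$h+Lf-b\geq0$ for $t\in[t_k,t_*]$.}
This function is nonnegative at $t_k$ and at least $2$ where $|x|=R$. For $\eta>0$, Lemma \ref{lem:MP}(a) shows that $h+Lf-b+\eta s$ has no approximate minimisers, and the claim follows from Remark \ref{rem:transfer}. Evaluating at $(X_*,t_*)$ gives $b_k\leq h_*$, so $b_{k+1}\leq h_*+1$.

\medskip
\noindent\textbf{Step 2:} \emph{Improving the bound.}
On $[t_k,t_{k+1}]$ let $z=f+2\e\geq\e$ and $\kappa=\gamma\e/(t_{k+1}-t_k)\leq\frac1{10}$. We claim that
\[\psi:=(h+Lf-b)+Lz-\frac{\kappa s}z\geq0 .\]
This holds at $t_k$ and where $|x|=R$. If it fails, consider an approximate minimiser with $j$ large. There $Lz^2<\kappa s$ by Step 1, so $z<\frac12$ and $\alpha:=\ip X\xi\geq\frac12$. The vector
\[\nu=\on\psi=2X-\mu\xi,\qquad L_*\leq\mu=2L+\frac{\kappa s}{z^2}\leq\frac{3\kappa s}{z^2},\]
is normal. Since $Q(\xi^\perp)=-Q(\xi^\top)$, the Cauchy--Schwarz inequality in the normal space gives
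\[4\alpha^2=\ip\nu{\xi^\perp}^2\leq\big(4\mu\alpha-4Q(X)\big)Q(\xi^\top)\leq4\mu(\alpha+1)Q(\xi^\top).\]
Thus $Q(\xi^\top)\geq1/(6\mu)\geq z^2/(18\kappa s)$, and
\[\partial_t\psi-\tr\on^2\psi=-\frac\kappa z+\frac{2\kappa s}{z^3}Q(\xi^\top)\geq\frac1z\Big(\frac19-\kappa\Big)>0 .\]
This contradicts Lemma \ref{lem:MP}(a), so $\psi\geq0$.

At $t_{k+1}$ we have $\kappa s=\gamma\e$, and $\e/z\geq\frac12-\frac f{4\e}$ by convexity. Hence $\psi\geq0$ gives $h+L_{k+1}f\geq b_{k+1}$, which completes the induction.
\end{proof}

This proves Theorem \ref{thm:regularity}(b).

\section{Entire solutions}\label{s:entire}

In this section we construct flows with prescribed domains. We first state the result and give the proof assuming the lemmas which follow it.

\begin{theorem}\label{thm:exist}
Let $M_0$ be a Lipschitz graph containing no null line, and let $\cD$ be a left-continuous family on $[0,T)$ with $D(M_0)\subset D_0$. There are $T^*\in(0,T]$ and a weak flow on $[0,T^*)$ starting at $M_0$ such that $D(M_t)\subset D_t$ and, for $s<T^*$ and $s\leq t<T$,
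\begin{equation}\label{eq:persist}
q\in D(M_s)\cap D_{[s,t]}\quad\Longrightarrow\quad t<T^*\text{ and }q\in D(M_t).
\end{equation}
If $\cD$ is minimal and $D_0=D(M_0)$, then $T^*=T$ and $D(M_t)=D_t$ for all $t$.
\end{theorem}
\begin{proof}
Lemma \ref{lem:smoothapprox} gives an approximating sequence of entire flows, and Proposition \ref{prop:compact} gives a limit satisfying the first claim. Its family $\cD'$ has $\cD'\preceq\cD$. So under the extra hypotheses $D(M_t)=D_t$ for $t<T^*$. If $T^*<T$, then $D_{[s,T^*]}\neq\emptyset$ for some $s<T^*$, which contradicts \eqref{eq:persist}.
\end{proof}

\subsection{Compactness}
Let $M_0$ and $\cD$ be as in the first sentence of Theorem \ref{thm:exist}. Fix a dense sequence $(\xi_i,c_i,t_i)$ in
\[\cK=\{(\xi,c,t)\,|\,\xi\in\cN,\ |\xi|=1,\ 0<t<T,\ \sigma_{D_t}(\xi)\leq c<\infty\}.\]
If $\cK$ is empty, everything involving the index $i$ is to be omitted.

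\begin{defses}
An \emph{approximating sequence} for $(M_0,\cD)$ consists of continuous families $M^j_t$, $t\in[0,T_j)$, of Lipschitz graphs with the following properties. For $t\geq T_j$ we set $M^j_t=\emptyset$ and $\delta^j(\cdot,t)=\infty$.
\begin{itemize}
\item[(A1)] $M^j_0\to M_0$.
\item[(A2)] If $\cC\subset\cD$ is compact and $j$ is large, then $\delta^j$ satisfies \eqref{eq:barrier} whenever $\{q\}\times[s,t]\subset\cC$.
\item[(A3)] For each $i\leq j$ there is a time $t$ with $|t-t_i|\leq1/j$ at which $\ip X{\xi_i}\leq c_i+1/j$ on $M^j_t\cap B_j$.
\end{itemize}
\end{defses}

\begin{proposition}\label{prop:compact}
Any approximating sequence has a subsequence which converges locally uniformly, on some interval $[0,T^*)$ with $0<T^*\leq T$, to a continuous family of Lipschitz graphs satisfying $\emptyset\neq D(M_t)\subset D_t$ and \eqref{eq:persist}.
\end{proposition}
\begin{proof}
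Pass to a subsequence so that $\delta^j$ converges in $[0,\infty]$ at every rational point of $\R^{n,m}\times[0,T)$. Call $t$ \emph{good} if there are a ball $B$ and a neighbourhood $I$ of $t$ in $[0,T)$ such that $B\times I\subset\cD$ and the $\delta^j$, for large $j$, are uniformly bounded on $B\times I$. The good times form an open set, which contains $0$ by (A1), Lemma \ref{lem:proper} and (A2). Let $T^*$ be the first time which is not good, or $T$ if there is none.

Fix $t<T^*$. Let $p$ be the centre of $B$ and let $C$ bound $F_{M^j_s}(p)$ for $s\in I$ and large $j$. By \eqref{eq:vertical} these graphs $M^j_s$ form a precompact set. Suppose that, along a subsequence,
\begin{equation}\label{eq:two}
r_j\leq s_j,\qquad r_j,s_j\to t,\qquad M^j_{r_j}\to M',\qquad M^j_{s_j}\to M''.
\end{equation}
If $X\in M'$, $\theta\in(0,1)$ and $q=(1-\theta)p+\theta X\in D_t$, then
\begin{equation}\label{eq:key}
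F_{M''}(q)\leq(1-\theta)C+\theta Q(X).
\end{equation}
To see this, approximate $X$ by $X_j\in M^j_{r_j}$. Use convexity of $F_{M^j_{r_j}}$ on the segment from $p$ to $X_j$, then (A2) on $[r_j,s_j]$, and then lower semicontinuity.

\medskip
\noindent\textbf{Step 1:} \emph{If $s_j\to t>0$, any subsequential limit $M''$ of $M^j_{s_j}$ lies in $\ov{D_t}$.}
Let $Y\notin\ov{D_t}$ and choose $q_0\notin D_t$ on the open segment from $p$ to $Y$. By left-continuity there are $q_k\to q_0$ and $\tau_k\to t$ with $\tau_k<t$ and $q_k\notin D_{\tau_k}$. By Lemma \ref{lem:regular}, there are points $(\eta_k,\ip{q_k}{\eta_k},\tau_k)\in\cK$. These subconverge to some $(\xi,c,t)\in\cK$ with $c=\ip{q_0}\xi$. As $\ip p\xi<c$, we have $\ip Y\xi>c$.

The point $(\xi,c,t)$ is a limit of points $(\xi_i,c_i,t_i)$ with $t_i<t$. So by (A3) and a diagonal argument we can arrange \eqref{eq:two}, along a further subsequence, with $\sigma_{M'}(\xi)\leq c$. Let $X_r\in M'$ be as in Lemma \ref{lem:ends}(a), and fix $\lambda>0$. With $X=X_r$ and $\theta=\lambda/r$, the point $q$ tends to $p+\lambda\xi\in D_t$ as $r\to\infty$. So \eqref{eq:key} gives
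\[F_{M''}(p+\lambda\xi)\leq C+2\lambda c .\]
Letting $\lambda\to\infty$ in the definition of $F_{M''}$ yields $\sigma_{M''}(\xi)\leq c$. Hence $Y\notin M''$.

\medskip
\noindent\textbf{Step 2:} \emph{In \eqref{eq:two} we have $M'=M''$.}
If $t=0$ it is enough to treat $r_j=0$, so in all cases we may assume $M'\subset\ov{D_t}$. Then \eqref{eq:key} applies to all $X\in M'$ and $\theta<1$. Letting $\theta\to1$ gives $\delta_{M''}(X)=0$, so $M'\subset M''$, and the two graphs are equal.

\medskip
\noindent\textbf{Step 3:} \emph{Completing the proof.}
By Step 2 and the Arzel\`a--Ascoli theorem, a further subsequence converges locally uniformly on $[0,T^*)$ to a continuous family $M_t$. By Step 1, $D(M_t)\subset D_t$, and $D(M_t)$ contains the interior of $B$ by Lemma \ref{lem:domain}.

Let $q\in D(M_s)\cap D_{[s,t]}$. Choose a cube $U$ with rational vertices containing $q$ in its interior, a rational $s'\leq s$ (with $s'<s$ unless $s=0$), and $t'>t$, so that $U\subset D(M_{s'})\cap D_{[s',t']}$. By Lemma \ref{lem:proper}, $\delta^j(\cdot,s')$ is bounded at the vertices along the further subsequence, and hence for large $j$ along the first one. By convexity of the Fitzpatrick function and (A2), the $\delta^j$ are bounded on $U\times[s',t']$ for large $j$. So all times in $[s,t]$ are good and $\delta_{M_t}<\infty$ on $U$. This proves \eqref{eq:persist}.
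\end{proof}

\subsection{Approximation by penalised flows}
For each $j$ choose intervals $J_{ij}=(s_{ij},t_{ij}]$, $i\leq j$, whose closures are disjoint and lie in $(0,T)\cap(t_i-\frac1j,t_i+\frac1j)$. If $\cC\subset\cD$ is compact, there is $\e>0$ such that, for large $j$,
\begin{equation}\label{eq:margin}
\ip q{\xi_i}\leq c_i-\e\qquad\text{whenever }(q,t)\in\cC\text{ and }t\in J_{ij},
\end{equation}
because then $B_\e(q)\subset D_{t_i}$.

\begin{lemma}\label{lem:penapprox}
There is an approximating sequence of penalised flows whose potentials vanish, for large $j$, on each compact subset of $\cD$.
\end{lemma}
\begin{proof}
As initial data take $(1-1/j)$ times the mollification of $u_0$ at scale $1/j$, so that (A1) holds. Let $\chi:\R\to\R$ be smooth and convex, with $\chi=0$ on $(-\infty,0]$, $\chi'>0$ on $(0,\infty)$ and $\chi'=1$ on $[1,\infty)$. For $i\leq j$ choose a timelike vector $\zeta$ with $|\zeta-\xi_i|\leq1/(2j^2)$, and a smooth $\beta\geq0$ with integral $1$ supported in the interior of $J_{ij}$. On $J_{ij}$ we put
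\[\Phi_j=\Lambda\beta(t)\chi(f),\qquad f=\ip X\zeta-c_i,\]
and $\Phi_j=0$ at all other times. The constants $\Lambda=\Lambda_{ij}$ are chosen below, in the order in which the intervals occur.

For any choice of constants, Lemma \ref{lem:penalised} gives a flow which is uniformly spacelike on bounded time intervals. On it each $Q(X-q)$ grows quadratically, so the proof of Lemma \ref{lem:barrier} gives \eqref{eq:barrier} whenever $\Phi_j$ vanishes on $\{q\}\times[s,t]$. By \eqref{eq:margin} the potentials vanish as claimed, and (A2) follows.

To arrange (A3), choose $q$ with $f(q)\leq0$. Then $h=Q(X-q)+2n(t-s_{ij})+\delta^j(q,s_{ij})$ is nonnegative on the flow during $J_{ij}$, whatever $\Lambda$ is. Choose $\e>0$ with $\e(h+1+t)\leq1/(2j)$ on $B_j\times J_{ij}$. Then choose $N\geq0$ so that
\[\psi=\e(h+1+t)-f+N\int_t^{t_{ij}}\beta\]
is nonnegative on the flow at time $s_{ij}$. At a negative minimum of $\psi$ we have $f\geq\e$, and Lemma \ref{lem:MP}(a) and \eqref{eq:sign} give
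\[\e-N\beta+\Lambda\beta\chi'(\e)|Q(\zeta)|\leq0 .\]
This is impossible if $\Lambda$ is large. For such $\Lambda$ we have $f\leq1/(2j)$ on $M^j_{t_{ij}}\cap B_j$, which implies (A3).
\end{proof}

\subsection{Approximation by entire flows}
We now remove the forcing term. We first make a simple observation.

\begin{lemma}\label{lem:inherit}
Let $\cG$ be a Lipschitz family such that each $t>0$ is the right endpoint of an interval $[s,t]$, $s<t$, on which $\cG$ is non-increasing. Then any family $\cD'\preceq\cG$ is Lipschitz.
\end{lemma}
\begin{proof}
Fix $t>0$, $R>0$ and a ball $B_r(p)\subset D'_t$. Let $s<t$ be close to $t$ and let $q\in D'_s\cap B_R$. Then $\dist(q,G_t)<\lambda(t-s)$, with $\lambda$ independent of $s$ and $q$. For $\theta=\lambda(t-s)/r$, the point $(1-\theta)q+\theta p$ lies in $D'_s\cap G_t=D'_s\cap G_{[s,t]}\subset D'_t$.
\end{proof}

\begin{lemma}\label{lem:smoothapprox}
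There is an approximating sequence of entire flows starting at $M_0$.
\end{lemma}
\begin{proof}
Define a family $\cG^j$ by
\[G^j_t=\Big\{q\,\Big|\,\ip q{\xi_i}<c_i+\frac{t_{ij}-t}{t-s_{ij}}\Big\}\quad\text{for }t\in J_{ij},\]
and $G^j_t=\R^{n,m}$ at all other times. It satisfies the hypotheses of Lemma \ref{lem:inherit}. Apply Lemma \ref{lem:penapprox} and Proposition \ref{prop:compact} to $(M_0,\cG^j)$. We obtain a limit flow $M^j_t$ on some $[0,T_j)$ which has $D(M^j_t)\subset G^j_t$ and satisfies \eqref{eq:persist} with $\cG^j$ and $T_j$ in place of $\cD$ and $T^*$. By Lemma \ref{lem:inherit} its family is Lipschitz.

The potentials used for this flow eventually vanish on each compact subset of $\cG^j$. A ray contained in $G^j_t$ is contained in $G^j_s$ for all $s<t$ close to $t$, so (R) holds. By Proposition \ref{prop:Osgood}, $M^j_t$ is an entire flow.

Properties (A1) and (A3) are clear. Let $\cC\subset\cD$ be compact, so that $\cC\subset\cG^j$ for large $j$ by \eqref{eq:margin}. Suppose $\{q\}\times[s,t]\subset\cC$ and $\delta^j(q,s)<\infty$. By Lemma \ref{lem:domain}(c), $q$ is a limit of points of $D(M^j_s)\cap G^j_{[s,t]}$. By \eqref{eq:persist}, $t<T_j$ and these points lie in $D(M^j_\tau)$ for all $\tau\in[s,t]$. Lemma \ref{lem:barrier} now gives (A2).
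\end{proof}

\section{Global properties of entire solutions}\label{s:global}

In this section we show that a flow is determined by its family, and that this family is always left-continuous and minimal.

\subsection{Uniqueness}

\begin{proposition}\label{prop:unique}
Two limit flows $M_t$ and $\widetilde M_t$ with the same initial data and the same family are equal.
\end{proposition}
\begin{proof}
Suppose that the flows agree at time $t_1$. By continuity it is enough to show that they agree for slightly longer. Translate and choose $t_2>t_1$ so that $0\in D_{[t_1,t_2]}$, and let $h$ satisfy \eqref{eq:h} for both flows. For $X\in M_t$, $Y\in\widetilde M_t$ and $t\in[t_1,t_2]$ consider
\[W(X,Y,t)=-\frac{e^{-t}\,Q(X-Y)}{h(X,t)\,h(Y,t)}.\]
Then $W\leq0$ at $t_1$. We show that $W\leq0$ throughout, which gives $M_t=\widetilde M_t$ by \eqref{eq:vertical}.

\medskip
\noindent\textbf{Step 1:} \emph{$\limsup W\leq0$ as $|X|+|Y|\to\infty$.}
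Take a sequence $(X_k,Y_k,\tau_k)$ with $\tau_k\to t$ and, without loss of generality, $|X_k|\to\infty$. We pass to subsequences freely.

Suppose first that $Y_k\to Y\in\widetilde M_t$. If $Q(X_k)/|X_k|\to\infty$ then eventually $W<0$. Otherwise, with $\xi$ and $c$ as in Lemma \ref{lem:ends}(b),
\[\frac{Q(X_k-Y_k)}{2|X_k|}\to c-\ip Y\xi\geq\sigma_{M_t}(\xi)-\sigma_{\widetilde M_t}(\xi)=0,\]
and the claim follows from \eqref{eq:h}.

Now suppose that $|Y_k|\to\infty$. As $Q$ is bounded below on both flows, it suffices to show that
\[\limsup\Big\langle\frac{X_k}{h(X_k,\tau_k)},\frac{Y_k}{h(Y_k,\tau_k)}\Big\rangle\leq0 .\]
Both vectors are bounded by \eqref{eq:h}. By Lemma \ref{lem:ends}(b), each subconverges to zero or to an element of $E(D_t)$. We conclude by Lemma \ref{lem:regular}.

\medskip
\noindent\textbf{Step 2:} \emph{There is no positive maximum.}
Suppose $\sup W>0$. By Step 1 we may apply Remark \ref{rem:transfer} to $\frac12\sup W-W$. So $W$ has a local maximum $\e_j$ on $M^j_t\times\widetilde M^j_t$, with $\e_j\to\sup W$, at points which subconverge. At such a point $(X,Y,t)$ the function
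\[\Psi=Q(X-Y)+\e_je^th(X,t)h(Y,t)\]
has a local minimum equal to zero. Write $\kappa=\e_je^t$, $a=h(X,t)$, $b=h(Y,t)$ and $Z=X-Y$, so that $Q(Z)=-\kappa ab$. We have
\[\on_X\Psi=2(Z+\kappa bX)=2(1+\kappa b)\Big(X-\frac Y{1+\kappa b}\Big).\]
As $j\to\infty$ the points $(Y/(1+\kappa b),t)$ subconverge to a point of $\cD$, because $0\in D_t$ and $\widetilde M_t\subset\ov{D_t}$. The same holds with $X$ and $Y$ exchanged. So by \eqref{eq:sign} both forcing terms in Lemma \ref{lem:MP}(b) are nonnegative for large $j$.

Take the bases of Lemma \ref{lem:frames}. As the gradients are normal, $\ip Z{e_i}=-\kappa b\ip X{e_i}$ and $\ip Z{\tilde e_i}=\kappa a\ip Y{\tilde e_i}$. Hence
\[\kappa\ip X{e_i}\ip Y{\tilde e_i}=\frac{\ip Z{e_i}\ip Z{\tilde e_i}}{Q(Z)} .\]
The Hessian of $\Psi$ in the direction $(e_i,\tilde e_i)$ is therefore
\begin{align*}
2Q(e_i-\tilde e_i)+8\kappa\ip X{e_i}\ip Y{\tilde e_i}+2\kappa(a+b)&=4-4\ip{S_Ze_i}{\tilde e_i}+2\kappa(a+b)\\
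&\leq2\kappa(a+b).
\end{align*}
Since $\partial_t\Psi=\kappa ab+2n\kappa(a+b)$, Lemma \ref{lem:MP}(b) gives $\kappa ab\leq0$, a contradiction.
\end{proof}

\subsection{The family of a flow}

\begin{proposition}\label{prop:necessary}
The family $\cD$ of a limit flow is left-continuous and minimal.
\end{proposition}
\begin{proof}
Suppose that an open set $U$ lies in $D_s$ for all $s<t$ close to $t$. By Lemma \ref{lem:barrier} and lower semicontinuity, $\delta(\cdot,t)<\infty$ on $U$. So $U\subset D_t$ by Lemma \ref{lem:domain}, and $\cD$ is left-continuous.

Now let $\cD'\preceq\cD$ with $D'_{t_1}=D_{t_1}$. By \eqref{eq:closed} it is enough to show that equality persists for slightly longer. Translate and choose $r>0$ and $t_2>t_1$ so that $B_r\subset D'_{[t_1,t_2]}$. The gauge function
\[\rho_t(X)=\inf\{\mu>0\,|\,X/\mu\in D'_t\}\]
is upper semicontinuous in $(X,t)$ and $r^{-1}$-Lipschitz in $X$. Let $h$ be as in \eqref{eq:h}. We claim that, for every $\e>0$,
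\[\psi=1-\rho_t(X)+\e(h+t)\geq0\qquad\text{for }X\in M_t,\ t\in[t_1,t_2].\]
This gives $M_t\subset\ov{D'_t}$, and so $D_t\subset D'_t$ by Lemma \ref{lem:regular}, as required.

The claim holds at $t_1$. Suppose $X_k\in M_{\tau_k}$, $\tau_k\to t$ and $|X_k|\to\infty$, with $h(X_k,\tau_k)/|X_k|$ bounded. By Lemma \ref{lem:ends}(b), $X_k/|X_k|$ subconverges to some $\xi\in E(D_t)\subset E(D'_t)$, and $\rho_t(\xi)=0$ by Lemma \ref{lem:regular}. It follows that $\rho=o(h)$ on the flow, so $\psi\to\infty$ at infinity.

If the claim fails, we therefore have approximate minimisers $(X_j,t_j)\to(X_0,t_0)$, and there is $\gamma>0$ with $\rho_{t_j}(X_j)>1+\gamma$ for large $j$. Since $X_0\in\ov{D_{t_0}}$, the points $X/\mu$ with $X$ near $X_0$ and $\mu\geq1+\gamma$ lie in $D_\tau$ for all $\tau$ near $t_0$. Let $X$ be near $X_j$, let $s\leq t_j$ be near $t_j$, and put $\mu=\rho_{t_j}(X)$. Then $X/\mu\in D_{[s,t_j]}\setminus D'_{t_j}$. As $\cD'\preceq\cD$, we get $X/\mu\notin D'_s$, that is, $\rho_s(X)\geq\rho_{t_j}(X)$.

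By Lemma \ref{lem:regular} there is $\xi_j\in\cN$ with $\sigma_{D'_{t_j}}(\xi_j)=1$ and $\ip{X_j}{\xi_j}=\rho_{t_j}(X_j)$. Then $\ip\cdot{\xi_j}\leq\rho_{t_j}$, so the smooth function $1-\ip X{\xi_j}+\e(h+t)$ also has a local minimum at $(X_j,t_j)$. Its gradient is $2\e(X-\xi_j/2\e)$. The $\xi_j$ subconverge to some $\xi\in E(D'_{t_0})$, and $\xi/2\e\in D'_{t_0}\subset D_{t_0}$. So for large $j$, Lemma \ref{lem:MP}(a) and \eqref{eq:sign} give $\e\leq0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:unique} and \ref{thm:main} and Corollary \ref{cor:cauchy}]
Weak flows are limit flows, so Proposition \ref{prop:unique} gives Theorem \ref{thm:unique}. The map in Theorem \ref{thm:main} is thus injective. It takes values in the stated set by Proposition \ref{prop:necessary}, and it is surjective by Theorem \ref{thm:exist}. The corollary follows using Theorem \ref{thm:regularity}(b).
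\end{proof}

\section{Applications and examples}\label{s:applications}

\subsection{Sharpness of the modulus}

\begin{proof}[Proof of Theorem \ref{thm:regularity}(c)]
We may take $n=m=1$, since the general case follows by taking the product with $\R^{n-1}\times\{0\}\subset\R^{n-1,m-1}$. In the null coordinates $a=x+y$, $b=y-x$ we have $Q=-ab$. The family
\[D_t=\big\{a>0,\ b>-\omega\big((1-t)_+\big)\big\}\]
is non-increasing, and it has modulus $\omega$ because $\omega$ is concave. Let $M_t$ be the corresponding weak flow starting at $\partial D_0$.

For large $k$ define $t_k<1$ by $\omega(1-t_k)=2^{-k}$. On $M_{t_k}$ the function $b$ has infimum $-2^{-k}$ and is unbounded above, so there is a point $X_k=(a_k,-2^{-k-1})\in M_{t_k}$, with $a_k\geq0$. As $X_k\in\ov{D_{t_{k+1}}}$, Lemma \ref{lem:barrier} gives
\[2^{-k-2}(a_{k+1}-a_k)=-Q(X_{k+1}-X_k)\leq2(t_{k+1}-t_k).\]
Since $\sum2^k(t_{k+1}-t_k)\leq\int_0^1ds/\omega(s)<\infty$, the $a_k$ are bounded. So $M_1$ contains a point with $b=0$. This point is not in $D_1$, and Lemma \ref{lem:domain}(a) gives a null ray.
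\end{proof}

\subsection{Arbitrary initial data}

\begin{proof}[Proof of Theorem \ref{thm:all}]
The Lipschitz condition is clearly necessary. Let $M_0$ be a Lipschitz graph and let $\kappa>0$.

\medskip
\noindent\textbf{Case 1: $M_0$ contains no null line.}
Translate so that $0\in D_0=D(M_0)$. If $D_0\neq\R^{n,m}$, put $D_t=e^{-\kappa t}D_0$. Otherwise fix $\xi\in\cN$ and put $D_t=\{\ip q\xi<1/(\kappa t)\}$ for $t>0$. These families are non-increasing, Lipschitz, and different for different $\kappa$. Corollary \ref{cor:cauchy} gives the flows.

\medskip
\noindent\textbf{Case 2: $M_0$ is the line $\{y=x\}\subset\R^{1,1}$.}
For $t>0$ let
\[w(x,t)=\max\{x+\kappa t,\,-x-1/t\},\qquad D_t=\{y>w(x,t)\}.\]
On each interval $[s,\infty)$ with $s>0$ this is a non-increasing Lipschitz family. Let $u^j$ be the entire flow on $[1/j,\infty)$ with these domains and with $u^j(\cdot,1/j)=w(\cdot,1/j)$.

For $t\geq1/j$ we have $u^j(x,1/j)\leq w(x,t)\leq u^j(x,t)$. So the point $(x,w(x,t))\in\ov{D_t}$ lies on this flow at some time in $[1/j,t]$. Lemma \ref{lem:barrier} and \eqref{eq:vertical} give
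\begin{equation}\label{eq:sandwich}
w(x,t)\leq u^j(x,t)\leq w(x,t)+\sqrt{2t}.
\end{equation}
Fix $s>0$. By \eqref{eq:sandwich}, $M^j_s$ subconverges to a graph $M_s$ whose domain lies in $D_s$ and contains $(0,y)$ for all large $y$. The flows form an approximating sequence for $(M_s,\cD)$ on $[s,\infty)$. So Proposition \ref{prop:compact} applies, and $T^*=\infty$ by \eqref{eq:persist}. The limit is a weak flow, and its family is Lipschitz by Lemma \ref{lem:inherit}. Hence it is smooth and spacelike for $t>s$.

A diagonal argument gives a solution $u$ on $\R\times(0,\infty)$ satisfying \eqref{eq:sandwich}. Therefore $u(x,t)\to x$ locally uniformly as $t\to0$. Also $u(0,t)/t\to\kappa$ as $t\to\infty$, so different $\kappa$ give different flows.

\medskip
\noindent\textbf{Case 3: $M_0$ contains a null line.}
By Lemma \ref{lem:domain}(b), after a translation and an element of $O(n)\times O(m)$ we have $M_0=\{y=x\}\times M_0'$, where $M'_0$ is a Lipschitz graph in $\R^{n-1,m-1}$. If $n=1$ or $m=1$, then $M_0'$ is a point or all of $\R^{n-1}$, and we keep it stationary. Otherwise it is the initial value of an entire flow on $[0,\infty)$, by induction on $n$. Products of entire flows are entire flows, so Case 2 completes the proof.
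\end{proof}

\subsection{Self-expanders}

\begin{proof}[Proof of Theorem \ref{thm:expanders}]
Let $M$ come out of $L$ and put $D=D(M)$, so that $D_t=\sqrt tD$ for $t>0$. Proposition \ref{prop:necessary} and Lemma \ref{lem:monotone}, applied on $[1,\infty)$, give $rD\subset D$ for $r\geq1$. Thus $\sigma_M\leq0$ on $E(D)$, and the same holds for $\sigma_L$. So $E(D)\subset E(D(L))$, and Lemma \ref{lem:monotone} applies on $[0,\infty)$. This gives $\bigcup rD\subset D(L)$, and the reverse inclusion holds because $\cD$ is open. The map is injective by Theorem \ref{thm:unique}.

Conversely, given $D$, the sets $D_0=D(L)$ and $D_t=\sqrt tD$ form a non-increasing Lipschitz family. Let $M_t$ be the entire flow given by Corollary \ref{cor:cauchy}. For $r>0$ the flow $rM_{t/r^2}$ has the same initial data and the same family, so it equals $M_t$. Hence $M_t=\sqrt tM_1$.
\end{proof}

\subsection{Rotating cones}
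We end with minimal families which are not monotone.

\begin{Example}\label{ex:rotate}
Let $m\geq2$ and let $e:[0,\infty)\to S^{m-1}$ be any Lipschitz path. Let $M_0$ be the graph of $|x|e(0)$ and put
\[D_t=\{(x,y)\,|\,|x|<y\cdot e(t)\}.\]
This is a Lipschitz family with $D_0=D(M_0)$, and $E(D_t)$ consists of the vectors $(x,|x|e(t))$ with $x\neq0$.

To see that it is minimal, let $\cD'\preceq\cD$ with $D'_s=D_s$. No null vector outside $E(D_t)$ pairs nonpositively with all of $E(D_t)$, so $E(D'_t)=E(D_t)$ by Lemma \ref{lem:regular}. For $t$ slightly larger than $s$, the points $(0,re(s))$, $r>0$, lie in $D'_s\cap D_{[s,t]}\subset D'_t$. So $\sigma_{D'_t}\geq0$, and $D'_t=D_t$. Minimality now follows from \eqref{eq:closed}.

By Corollary \ref{cor:cauchy} there is exactly one entire flow from $M_0$ with these domains. By Lemma \ref{lem:ends}(a), its asymptotic cone at time $t$ is the graph of $|x|e(t)$.
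\end{Example}

\appendix

\section{Existence for the penalised flow}\label{app:penalised}

\begin{lemma}\label{lem:penalised}
Let $\Phi$ be a potential such that $\on\Phi$ and all its derivatives are bounded. Let $u_0$ be smooth, with Lipschitz constant less than $1$ and with all derivatives of positive order bounded. There is a penalised flow on $[0,\infty)$ starting at $u_0$ which, on bounded time intervals, is uniformly spacelike and has bounded derivatives of all positive orders.
\end{lemma}
\begin{proof}
In terms of the graph function the equation is
\[\partial_tu=g^{ij}D^2_{ij}u-Du(D_x\Phi)-D_y\Phi .\]
The principal part is scalar, so Schauder theory and the contraction mapping theorem give a short-time solution for which $u-u_0$ and all its derivatives are bounded. It continues as long as $v$ and $\|\II\|$ stay bounded, since these bound $D^2u$ and $\partial_tu$, and hence a parabolic H\"older norm of $Du$.

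Write $V=\on\Phi$ and parametrise locally so that $\frac{dX}{dt}=H+V$. The time derivative of $v^2$ or of $\|\II\|^2$ is the sum of its derivatives under the velocities $H$ and $V$. Under $V$ we have $\frac d{dt}g_{ij}=2\on^2\Phi(X_i,X_j)\geq0$, and so
\[\frac d{dt}Q(\nabla y^A)\leq2\ip{\nabla y^A}{\nabla(dy^A(V))}\leq Cv^2 .\]
Also, under $V$ the derivative of $\II$ is affine in $\II$, with coefficients bounded in terms of $v$ and $\Phi$. With \eqref{eq:LL} we obtain
\[\ho v^2\leq Cv^2,\qquad\ho\|\II\|^2\leq C(v)\big(1+\|\II\|^2\big).\]
On compact subintervals of the existence time both functions are bounded, and in graphical coordinates the operator has bounded coefficients. So the maximum principle on $\R^n$ applies. It bounds first $v$ and then $\|\II\|$ on every bounded time interval.
\end{proof}

\end{document}
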